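\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\na}{\nabla}
\newcommand{\s}{\sigma}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\ind}{ind}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title[Stable minimal surfaces in hyperk\"ahler 4-manifolds]{Stable minimal surfaces and mean curvature flow\\ in hyperk\"ahler 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
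\subjclass[2020]{Primary: 53C42, Secondary: 53C26, 53E10}
\keywords{stable minimal surfaces, K3 surfaces, mean curvature flow, Bernstein problem}

\begin{document}
\maketitle

Kunikawa and Takahashi \cite{KT20} proved that holomorphic curves in a hyperk\"ahler 4-manifold attract the nearby mean curvature flows. We ask when anything else can do so. We show that a closed oriented stable minimal surface in a hyperk\"ahler 4-manifold is holomorphic if and only if its normal Euler number is at least $-2$, apart from one degenerate case in genus two which occurs in flat tori. In particular, every embedded stable minimal surface of nonnegative self-intersection in a K3 surface is holomorphic. This is the optimal extension of Micallef's theorem on flat tori. It yields a sharp gap for the twistor energy, and a convergence theorem for generic flows of bounded curvature with no smallness assumption. The same method shows that every complete oriented stable minimal surface of finite topology in $\R^4$ is holomorphic.

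\section{Introduction}

Let $(M,\bar g)$ be a hyperk\"ahler 4-manifold, with parallel orthogonal complex structures $J_1,J_2,J_3$ such that $J_1J_2=J_3$. We give $M$ the complex orientation. For $c\in\R^3$ put $J_c=\sum_d c_dJ_d$. The structures $J_c$ with $c\in\S^2$ form the \emph{twistor family}. All surfaces in this paper are immersed, connected, oriented and without boundary. A surface is called \emph{holomorphic} if it is a complex curve for some member of the twistor family.

Holomorphic curves minimize area, so one may try to find them by decreasing area. This is the idea behind the mean curvature flow (MCF) approach to Yau's question of how to deform a symplectic surface into a holomorphic one \cite{Wan01}. It was carried out in \cite{KT20} for initial surfaces which are already almost holomorphic. For arbitrary initial data, an area-decreasing process can at best be expected to stop at a stable minimal surface. The approach therefore depends on the following question: \emph{which stable minimal surfaces are holomorphic?}

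In a flat torus $\T^4$ all closed ones are, for one of the two orientations, by a theorem of Micallef \cite{Mic84}. The same was hoped for in K3 surfaces, until counterexamples were found \cite{MW06}, \cite{Fos19}. We show that the failure is accounted for by one topological number.

\subsection{Main result}
For a closed surface $L$, let $e(L)$ be the Euler number of its normal bundle. It is even, and it equals $[L]\cdot[L]$ when $L$ is embedded. A holomorphic curve of genus $g$ has $e(L)=2g-2$, so $e(L)\geq-2$ is necessary for $L$ to be holomorphic.

The \emph{index} $\ind(L)$ of a minimal surface is the largest dimension of a space of compactly supported normal fields on which the second variation of area is negative definite. The surface is \emph{stable} if $\ind(L)=0$. We call a closed minimal surface \emph{exceptional} if it is stable, has genus two and $e(L)=-2$, and carries four linearly independent Jacobi fields.

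\begin{thm}[Holomorphicity of stable surfaces]\label{main}
Let $L$ be a closed minimal surface in a hyperk\"ahler 4-manifold which is neither holomorphic nor exceptional. Then
\[
\ind(L)\geq\tfrac14\,e(L)+1 .
\]
Consequently, a non-exceptional closed stable minimal surface is holomorphic if and only if $e(L)\geq-2$.
\end{thm}

Thus, for every hyperk\"ahler metric on a K3 surface, an embedded closed stable minimal surface with $[L]\cdot[L]\geq0$ is holomorphic, and so minimizes area in its homology class. The same holds for $[L]\cdot[L]=-2$ unless $L$ is exceptional.

Every surface has a \emph{complex phase} $\Psi\colon L\to\S^2$, determined by $J_\Psi e_1=e_2$ for an oriented orthonormal tangent frame \cite{LW07}. It is constant exactly when $L$ is holomorphic. The \emph{twistor energy} of \cite{KT20} is $\cT(L)=\int_L|\na\Psi|^2d\mu$. In these terms Theorem \ref{main} is a gap theorem with an explicit constant.

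\begin{cor}[Sharp energy gap]\label{gap}
Let $L$ be a closed stable minimal surface of genus $g$ which is not exceptional. Then either $\cT(L)=0$ or $\cT(L)\geq8\pi(g+1)$.
\end{cor}

For the flow we obtain the following. Fix a closed surface $L$ of genus $g$. Let $\cI$ be the space of immersions $L\to M$ with $e\geq-2$, or with $e\geq0$ if $g=2$. It is a Baire space in the $C^\infty$ topology.

\begin{thm}[Generic convergence of the MCF]\label{flow}
Let $M$ be compact. For every initial surface outside a meagre subset of $\cI$, either the second fundamental form is unbounded along the MCF, or the flow exists for all time and converges smoothly, up to reparametrization, to a holomorphic curve.
\end{thm}

The method also applies to noncompact surfaces. In $\R^4$ there is one twistor family for each orientation, and in the next statement ``holomorphic'' refers to either of them.

\begin{thm}[Bernstein theorem in $\R^4$]\label{bern}
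Let $L$ be a complete minimal surface in $\R^4$ which is not holomorphic.
\begin{enumerate}
\item If $L$ carries a nonconstant bounded holomorphic function, then $\ind(L)=\infty$.
\item If $L$ has finite topology, then $\ind(L)\geq1$, and $\ind(L)<\infty$ only if $L$ has finite total curvature.
\end{enumerate}
In particular, every complete stable minimal surface of finite topology in $\R^4$ is holomorphic.
\end{thm}

All of these results come from one identity. On a minimal surface the normal bundle factors as $N=E\otimes S$, where $S=\Psi^*\cO(1)$ and $E=K_L\otimes S$. The bundle $S$ has two distinguished sections $\tau_1,\tau_2$. For every compactly supported section $\s$ of $E$, the second variation $Q$ satisfies
\[
\sum_{k=1}^2\big(Q(\s\tau_k)+Q(i\s\tau_k)\big)=4\int_L|\db\s|^2d\mu .
\]
So it suffices to find a holomorphic section of $E$, which is much easier than finding one of $N$. On a closed surface the conjugates of $\tau_1,\tau_2$ are holomorphic sections of the Serre dual of $E$, and they contribute the two extra sections needed to reach the threshold $-2$. In $\R^4$ the bundles $E$ belonging to the two orientations are Serre dual to each other, and we play one against the other.

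\subsection{Examples and relation to other results}

\subsubsection{Stable surfaces in K3}
The closest earlier work is that of Micallef and Wolfson \cite{MW93}. Their averaged second variation formula, reproved in Proposition \ref{jac}, shows that a closed stable surface is holomorphic if $N$ has a nonzero holomorphic section. The Riemann--Roch theorem provides one when $e(L)\geq g$. Theorem \ref{main} removes the dependence on the genus. The general ideas of averaging the second variation and of producing test fields by Riemann--Roch go back to Lawson--Simons \cite{LS73} and Siu--Yau \cite{SY80}.

The threshold cannot be lowered. The double cover of the Atiyah--Hitchin manifold contains a strictly stable sphere with $e=-4$ \cite{MW93}, and Foscolo \cite{Fos19} constructed K3 metrics containing such spheres. They give equality in Theorem \ref{main} and in Corollary \ref{gap}.

\subsubsection{Flat tori}
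Reversing the orientation of $\T^4$ changes the sign of $e$, so Theorem \ref{main} contains Micallef's theorem for immersed surfaces. A smooth theta divisor which is holomorphic for the opposite orientation is exceptional. Hence the exception is needed, although we do not know whether it occurs in a K3 surface. The Schwarz P surface in $\T^3\subset\T^4$ has $e=0$ and index one \cite{Ros92}, which is another case of equality.

\subsubsection{Complete surfaces in Euclidean space}
Complete stable minimal surfaces in $\R^3$ are planes \cite{dCP79}, \cite{FS80}, \cite{Pog81}, and finite index is equivalent to finite total curvature \cite{FC85}. Micallef \cite{Mic84} proved that a complete stable surface in $\R^4$ is holomorphic if it is parabolic, or if one of its complex phases omits an open set. His test fields are normal projections of constant vectors, and they are the model for our fields $\s\tau_k$. Theorem \ref{bern} needs no assumption on conformal type, area growth or the Gauss map. To our knowledge it is new even for simply connected surfaces. We do not settle the case of non-parabolic surfaces of infinite topology without nonconstant bounded holomorphic functions.

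\subsubsection{Mean curvature flow}
The results of \cite{LW07}, \cite{QS19} and \cite{KT20} assume that $\Psi$ omits part of $\S^2$ or has small energy. The phase of a closed non-holomorphic minimal surface is surjective, so such surfaces are invisible under those hypotheses. Theorem \ref{flow} shows that generic flows in $\cI$ avoid them anyway. It does not exclude singularities. These occur in finite time \cite{Nev13}, \cite{Sze26}, and in Gibbons--Hawking spaces also in infinite time \cite{LT26}. In fact, if $e\neq2g-2$, the theorem says that generic flows in $\cI$ have unbounded curvature. The passage from linear instability to genericity is a standard cone argument, used for singularities of the MCF in \cite{CM19}.

\subsection{Organization of the paper}
Section 2 expresses the normal bundle and the Jacobi operator in terms of the complex phase. In Section 3 we prove the basic identity and apply it to surfaces of finite index. We then treat closed surfaces, complete surfaces in $\R^4$, and finally the flow.

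\section{The complex phase of a minimal surface}

A Hermitian line bundle $F\to L$ with a unitary connection $\na=\partial+\db$ is a holomorphic line bundle via $\db$. Let $R_F$ be its curvature function, normalized so that $R_{TL}$ is the Gauss curvature $\kappa$. We will use the Bochner--Kodaira formulas
\begin{equation}\label{bk}
\na^*\na=2\db^*\db+R_F=2\partial^*\partial-R_F .
\end{equation}
We write $\langle\cdot,\cdot\rangle$ for real inner products, $(\cdot,\cdot)$ for Hermitian ones, and $\|\cdot\|$ for $L^2$ norms. The symbol $\cong$ denotes a parallel unitary isomorphism.

The structure $J_\Psi$ preserves $TL$ and the normal bundle $N$, and makes both into Hermitian line bundles. We denote its action on them by $i$. On $T_c\S^2$ we use the complex structure $\xi\mapsto c\times\xi$. The following facts are well known \cite{Web84}, \cite{LW07}, and we prove them to fix the signs.

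\begin{lem}\label{phase}
We have $N\cong K_L\otimes\Psi^*T\S^2$, where $K_L$ is the canonical bundle. If $L$ is minimal, then $\Psi$ is anti-holomorphic, and
\begin{equation}\label{dpsi}
|\na\Psi|^2=2|b-ia|^2,\qquad a=A(e_1,e_1),\quad b=A(e_1,e_2),
\end{equation}
where $A$ is the second fundamental form.
\end{lem}

\begin{proof}
If $\xi\perp\Psi$, then $J_\xi$ anticommutes with $J_\Psi$ and exchanges $TL$ with $N$. Moreover $J_{\Psi\times\xi}=J_\Psi J_\xi$. Hence $(\xi,X)\mapsto J_\xi X\in N$ is complex linear in $\xi$ and antilinear in $X\in TL$, and $|J_\xi X|=|\xi||X|$. Differentiate and take normal parts. Since $J_\Psi X$ and $J_\xi A(\cdot,X)$ are tangent, we get
\[
\na(J_\xi X)=J_{\na\xi}X+J_\xi\na X .
\]
As $\overline{TL}\cong K_L$, the first claim follows.

Differentiating the tangent field $J_\Psi X$ gives $J_{d\Psi(Y)}X=A(Y,iX)-iA(Y,X)$. If $L$ is minimal, it follows that
\[
J_{d\Psi(e_1)}e_1=b-ia,\qquad J_{d\Psi(e_2)}e_1=-a-ib=-i(b-ia).
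\]
This proves the remaining claims.
\end{proof}

From now on $L$ is minimal. Let $\cO(1)\to\S^2$ carry the Fubini--Study metric, so that $\cO(1)^2\cong T\S^2$. It has holomorphic sections $t_1,t_2$ with $|t_1|^2+|t_2|^2=1$, whose ratio is a stereographic coordinate. Put
\[
S=\Psi^*\cO(1),\qquad E=K_L\otimes S,\qquad \tau_k=\Psi^*t_k .
\]
Then $N\cong E\otimes S$. The Jacobian of $\Psi$ is $-\frac12|\na\Psi|^2$, so
\begin{equation}\label{curv}
R_S=-\tfrac14|\na\Psi|^2,\qquad R_E=-\kappa-\tfrac14|\na\Psi|^2,\qquad R_N=-\kappa-\tfrac12|\na\Psi|^2 .
\end{equation}
In particular, for a closed minimal surface of genus $g$,
\begin{equation}\label{web}
e(L)=2g-2+2\deg\Psi,\qquad \cT(L)=4\pi\big(2g-2-e(L)\big).
\end{equation}

\begin{lem}\label{tau}
We have $\partial\tau_k=0$, $\na^*\na\tau_k=\frac14|\na\Psi|^2\tau_k$, and
\[
\sum_k|\tau_k|^2=1,\qquad\sum_k(\na\tau_k,\tau_k)=0,\qquad\sum_k|\na\tau_k|^2=\tfrac14|\na\Psi|^2 .
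\]
The conjugates $\bar\tau_k=(\cdot,\tau_k)$ are holomorphic sections of $S^{-1}$. They are linearly independent if $\Psi$ is not constant.
\end{lem}

\begin{proof}
Since $t_k$ is holomorphic and $\Psi$ is anti-holomorphic, $\partial\tau_k=0$. Thus $\bar\tau_k$ is holomorphic, and \eqref{bk} gives the formula for $\na^*\na\tau_k$. Applying $\db$ to $\sum|\tau_k|^2=1$ gives the second sum, and applying the Laplacian gives the third. Finally, $\tau_1/\tau_2=(t_1/t_2)\circ\Psi$ is constant only if $\Psi$ is.
\end{proof}

The second variation of area is $Q(s,\xi)=\int_L\langle\cJ s,\xi\rangle d\mu$, where $\cJ$ is the Jacobi operator. We write $Q(s)=Q(s,s)$.

\begin{prop}[cf.\ \cite{MW93}]\label{jac}
We have $\cJ=\cJ_0-B$, where $B$ is a symmetric, complex antilinear endomorphism of $N$ and
\[
\cJ_0=\na^*\na+\kappa=2\db^*\db-\tfrac12|\na\Psi|^2 .
\]
\end{prop}

\begin{proof}
Let $\bar\kappa(\cdot,\cdot)$ denote the sectional curvature of $M$. Then $\cJ=\na^*\na-W$, where $W$ is symmetric and, for a unit normal vector $\nu$,
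\[
\langle W\nu,\nu\rangle=\sum_{j,k}\langle A(e_j,e_k),\nu\rangle^2+\sum_j\bar\kappa(e_j,\nu).
\]
Since $M$ is Ricci-flat, the Gauss equation gives
\[
\operatorname{tr}W=|A|^2-2\bar\kappa(e_1,e_2)=-2\kappa .
\]
So $W=-\kappa+B$ with $B$ symmetric and trace-free, and such an endomorphism of a Hermitian line is antilinear. The second formula for $\cJ_0$ follows from \eqref{bk} and \eqref{curv}.
\end{proof}

\section{Second variation and mean curvature flow}

\subsection{The basic identity}
A section $\s$ of $E$ determines four normal fields,
\[
\s\tau_1,\quad i\s\tau_1,\quad\s\tau_2,\quad i\s\tau_2 ,
\]
which we call its \emph{associated fields}.

\begin{prop}\label{key}
If $\s$ has compact support, then
\begin{equation}\label{id1}
\sum_k\big(Q(\s\tau_k)+Q(i\s\tau_k)\big)=4\|\db\s\|^2 .
\end{equation}
If $\s$ is holomorphic, then at every point
\begin{equation}\label{id2}
\sum_k|\cJ_0(\s\tau_k)|^2=|\na\Psi|^2|\na\s|^2 .
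\end{equation}
\end{prop}

\begin{proof}
Since $B$ is antilinear, Proposition \ref{jac} gives
\[
Q(s)+Q(is)=\int_L\big(4|\db s|^2-|\na\Psi|^2|s|^2\big)d\mu .
\]
By Lemma \ref{tau}, $\sum|\s\tau_k|^2=|\s|^2$ and
\[
\sum_k|\db(\s\tau_k)|^2=|\db\s|^2+\tfrac14|\na\Psi|^2|\s|^2 ,
\]
because the cross terms cancel. This proves \eqref{id1}.

If $\db\s=0$, then $\na^*\na\s=R_E\s$ by \eqref{bk}. By \eqref{curv} and Lemma \ref{tau}, the terms of order zero cancel in $\cJ_0(\s\tau_k)$, leaving
\[
\cJ_0(\s\tau_k)=-2\sum_j\na_{e_j}\s\otimes\na_{e_j}\tau_k=-4\,\na_{e_1}\s\otimes\na_{e_1}\tau_k .
\]
Here we used $\na_{e_2}\s=i\na_{e_1}\s$ and $\na_{e_2}\tau_k=-i\na_{e_1}\tau_k$. Now \eqref{id2} follows from $|\na_{e_1}\s|^2=\frac12|\na\s|^2$ and $\sum|\na_{e_1}\tau_k|^2=\frac18|\na\Psi|^2$.
\end{proof}

\subsection{Surfaces of finite index}
In this subsection $L$ may be noncompact, and $I=\ind(L)$ is assumed finite.

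\begin{lem}\label{cs}
There are complex linear functionals $\ell_1,\dots,\ell_{2I}$ on smooth sections of $E$, depending only on the restriction to a fixed compact set, with the following property. For every $\xi\in C_c^\infty(N)$ there is a constant $C_\xi$ such that
\[
|Q(s,\xi)|\leq C_\xi\|\db\s\|
\]
whenever $\s\in C_c^\infty(E)$ is annihilated by all $\ell_j$ and $s$ is one of its associated fields.
\end{lem}

\begin{proof}
Let $V\subset C_c^\infty(N)$ be an $I$-dimensional space on which $Q$ is negative definite, and let $V^\perp$ be its $Q$-orthogonal complement. Then $C_c^\infty(N)=V\oplus V^\perp$, and $Q\geq0$ on $V^\perp$. Take the functionals
\[
\s\mapsto Q(\s\tau_k,\eta)-iQ(i\s\tau_k,\eta),
\]
where $k=1,2$ and $\eta$ runs through a basis of $V$. If they annihilate $\s$, all four associated fields lie in $V^\perp$. Each of them then satisfies $0\leq Q(s)\leq4\|\db\s\|^2$ by \eqref{id1}. Let $\xi^\perp$ be the component of $\xi$ in $V^\perp$. The Cauchy--Schwarz inequality on $V^\perp$ gives
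\[
|Q(s,\xi)|=|Q(s,\xi^\perp)|\leq2Q(\xi^\perp)^{1/2}\|\db\s\| .\qedhere
\]
\end{proof}

We call a holomorphic section $\s$ of $E$ \emph{admissible} if there are functions $\chi_n\in C_c^\infty(L)$, equal to $1$ on any given compact set for large $n$, such that
\[
\int_L|\na\chi_n|^2|\s|^2d\mu\to0 .
\]
For a fixed fibre metric on $E$, this integral depends only on the conformal structure of $L$. So $\s$ is admissible in each of the following cases:
\begin{itemize}
\item $L$ is closed;
\item $|\s|^2$ is integrable for some complete conformal metric on $L$;
\item $\s$ is bounded and $L$ is conformally a closed Riemann surface with finitely many punctures (use logarithmic cutoff functions).
\end{itemize}

\begin{prop}\label{count}
Let $\cH$ be a complex vector space of admissible sections of $E$ with $\dim\cH>2I$. Then $B\equiv0$. Moreover, there is a nonzero $\s\in\cH$ whose associated fields are Jacobi fields and which satisfies $|\na\Psi||\na\s|\equiv0$.
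\end{prop}

\begin{proof}
Choose a nonzero $\s\in\cH$ annihilated by the functionals of Lemma \ref{cs}. They also annihilate $\chi_n\s$ for large $n$, and $\|\db(\chi_n\s)\|\to0$. Hence $Q(s,\xi)=0$ for each associated field $s$ of $\s$ and each $\xi\in C_c^\infty(N)$. That is, the associated fields are Jacobi fields.

Since $\cJ_0$ is complex linear and $B$ is antilinear, the equations $\cJ(\s\tau_k)=\cJ(i\s\tau_k)=0$ give
\[
\cJ_0(\s\tau_k)=0,\qquad B(\s\tau_k)=0 .
\]
The first equation and \eqref{id2} give $|\na\Psi||\na\s|\equiv0$. The second gives $B\equiv0$, because $\s$ has isolated zeros and $\tau_1,\tau_2$ have no common zero.
\end{proof}

\subsection{Closed surfaces}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L$ be closed, minimal and not holomorphic. Then $\Psi$ is anti-holomorphic and nonconstant. So $\deg\Psi<0$, and $\na\Psi$ has only finitely many zeros.

\textbf{Step 1. (Counting sections)}:
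We have $K_L\otimes E^{-1}=S^{-1}$, and $h^0(S^{-1})\geq2$ by Lemma \ref{tau}. The Riemann--Roch theorem and \eqref{web} give
\[
h^0(E)=h^0(S^{-1})+g-1+\deg\Psi\geq2+\tfrac12e(L).
\]

\textbf{Step 2. (The exceptional case)}:
Suppose that $\ind(L)<\frac14e(L)+1$. Then $h^0(E)>2\ind(L)$. By Proposition \ref{count}, $E$ has a nonzero parallel section $\s$ whose associated fields are Jacobi fields. These four fields are linearly independent over $\R$, since $\tau_1,\tau_2$ are independent over $\mathbb{C}$.

As $E$ is trivial, $2g-2+\deg\Psi=0$. Hence $g\geq2$, and $e(L)=2-2g$ by \eqref{web}. Our assumption now reads $0\leq\ind(L)<(3-g)/2$. This forces $g=2$, $e(L)=-2$ and $\ind(L)=0$, so $L$ is exceptional.

This proves the inequality. It shows that a stable surface which is neither holomorphic nor exceptional has $e(L)\leq-4$. Conversely, a holomorphic curve has $e(L)=2g-2\geq-2$ by \eqref{web}.
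\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
If $\cT(L)\neq0$, then $e(L)\leq-4$, and \eqref{web} gives $\cT(L)\geq4\pi(2g+2)$.
\end{proof}

\subsection{Complete surfaces in $\R^4$}
On a noncompact surface we replace Riemann--Roch by a duality argument in the style of H\"ormander \cite{Hor65}. Recall that the $L^2$ norm of a bundle-valued 1-form is conformally invariant.

\begin{lem}\label{dual}
Let $F$ be a Hermitian holomorphic line bundle on $L$, let $U$ be a coordinate disc centred at $p$, and let $\ell_1,\dots,\ell_m$ be complex linear functionals on $C_c^\infty(F)$, where $m\geq0$. Suppose that for every smooth $F^{-1}$-valued 2-form $\beta$ with compact support in $U$, there is a constant $C_\beta$ such that
\[
\Big|\int_Lu\beta\Big|\leq C_\beta\|\db u\|\qquad\text{for all }u\in C_c^\infty(F)\text{ annihilated by }\ell_1,\dots,\ell_m .
\]
Then $K_L\otimes F^{-1}$ has a meromorphic section which is square integrable outside $U$ and has exactly one pole. The pole is at $p$ and has order at most $m+1$.
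\end{lem}

\begin{proof}
Let $z$ be the coordinate on $U$, let $\theta$ be a holomorphic frame of $K_L\otimes F^{-1}$ there, and let $\chi\in C_c^\infty(U)$ equal $1$ near $p$. For $1\leq j\leq m+1$ put
\[
\theta_j=\chi z^{-j}\theta,\qquad\beta_j=\db\chi\wedge z^{-j}\theta .
\]
By the hypothesis and the Riesz representation theorem, there is an $L^2$ section $\rho_j$ of $K_L\otimes F^{-1}$ such that the functional
\[
u\mapsto\int_Lu\beta_j-\int_L\db u\wedge\rho_j
\]
vanishes on the common kernel of $\ell_1,\dots,\ell_m$. These $m+1$ functionals therefore lie in the span of $\ell_1,\dots,\ell_m$. So some nontrivial combination of them, with coefficients $c_j$, is zero. This means that
\[
\db\sum_jc_j\rho_j=-\sum_jc_j\beta_j
\]
in the sense of distributions. In particular $\sum c_j\rho_j$ is smooth, and it is holomorphic near $p$. The section $\sum c_j(\rho_j+\theta_j)$ has the required properties.
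\end{proof}

\begin{proof}[Proof of Theorem \ref{bern}]
\textbf{Step 1. (The two twistor families)}:
We mark the objects belonging to the two orientations of $\R^4$ by $\pm$. The two complex structures agree on $TL$ and are opposite on $N$. The forms $Q$ and the endomorphisms $B$ are the same for both. We claim that $K_L\otimes S_+\otimes S_-$ has a parallel unit section, so that
\begin{equation}\label{serre}
E_\pm\cong S_\mp^{-1},\qquad K_L\otimes E_+^{-1}\cong E_- .
\end{equation}
Indeed, this bundle and its connection are pulled back by the Gauss map from the Grassmannian of oriented planes. The first computation in Lemma \ref{phase} applies there to the tautological bundles. It gives $K_L\otimes S_+^2\cong N$ and $K_L\otimes S_-^2\cong N^{-1}$ already at the level of the Grassmannian. So the bundle in question is flat there. The Grassmannian is $\S^2\times\S^2$, which is simply connected, and the claim follows.

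In a unitary frame of $N$, with $a,b$ as in \eqref{dpsi}, the endomorphism $W$ of Proposition \ref{jac} is
\[
Ws=2\langle a,s\rangle a+2\langle b,s\rangle b=(|a|^2+|b|^2)s+(a^2+b^2)\bar s .
\]
Since $|\na\Psi_\pm|^2=2|b\mp ia|^2$, we obtain
\begin{equation}\label{Bformula}
|B|=\tfrac12|\na\Psi_+||\na\Psi_-|,\qquad|A|^2=\tfrac12\big(|\na\Psi_+|^2+|\na\Psi_-|^2\big),
\end{equation}
where $|B|$ is the operator norm. As $L$ is not holomorphic, both phases are nonconstant, so $B\not\equiv0$. Proposition \ref{count} therefore gives
\begin{equation}\label{bound}
\dim\cH\leq2\ind(L)\quad\text{for every space $\cH$ of admissible sections of $E_+$ or of $E_-$.}
\end{equation}

\textbf{Step 2. (Bounded holomorphic functions)}:
Let $f$ be a nonconstant bounded holomorphic function, and suppose that $I=\ind(L)$ is finite. We work first with the orientation $+$. Choose a coordinate disc $U$, centred at $p$, on which $B$ and $\tau_1$ do not vanish. By Proposition \ref{jac},
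\[
2\int_L\langle Bs,\xi\rangle d\mu=Q(is,i\xi)-Q(s,\xi).
\]
So Lemma \ref{cs} gives
\[
\Big|\int_L\langle B(\s\tau_1),\xi\rangle d\mu\Big|\leq C_\xi\|\db\s\|
\]
for all $\s\in C_c^\infty(E_+)$ annihilated by $\ell_1,\dots,\ell_{2I}$. The bundle map $\s\mapsto B(\s\tau_1)$ is invertible on $U$. Hence, for $\beta$ supported in $U$, the real and imaginary parts of $\s\mapsto\int\s\beta$ are functionals of this form.

Lemma \ref{dual} now applies to $F=E_+$. By \eqref{serre} it gives a nonzero meromorphic section $\rho$ of $E_-$. This section is square integrable outside $U$, and its only pole is at $p$, of order at most $2I+1$. The sections
\[
(f-f(p))^n\rho,\qquad n\geq2I+1,
\]
are holomorphic, linearly independent and square integrable. Since $L$ is complete, they span an infinite-dimensional space of admissible sections. This contradicts \eqref{bound} and proves (1).

\textbf{Step 3. (Finite topology)}:
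A Riemann surface of finite topology is obtained from a closed one $\bar L$ by removing finitely many disjoint points and closed discs. If a disc is removed, a meromorphic function on $\bar L$ whose only pole is inside that disc is bounded on $L$, and (1) applies. So assume that only points are removed. There is at least one, since $L$ is not compact.

By \eqref{serre} and Lemma \ref{tau}, $E_+\cong S_-^{-1}$ has nonzero bounded holomorphic sections. They are admissible, so $\ind(L)\geq1$ by \eqref{bound}. This is Micallef's case.

Suppose finally that the total curvature is infinite. By \eqref{Bformula} we may assume that the curvature form
\[
\Theta=\tfrac14|\na\Psi_-|^2d\mu\geq0
\]
of $E_+$ has infinite integral. Fix a point $p$ where $\Theta>0$. Let $g_0$ be a complete conformal metric on $L$ which is flat and cylindrical near the punctures. Its curvature form $\Theta_0$ has compact support and integral $2\pi\chi(L)\leq2\pi$.

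Given an integer $n\geq2$, choose $\phi\in C_c^\infty(L)$ with $0\leq\phi<1$ and
\[
\int_L(\Theta_0+\phi\Theta)=2\pi n .
\]
Then the line bundle $\cO(np)$ on $\bar L$ has a smooth metric with curvature form $\Theta_0+\phi\Theta$. Put
\[
F=K_L\otimes E_+^{-1}\otimes\cO(np),
\]
where $K_L$ now carries the metric induced by $g_0$. The curvature form of $F$ is $-(1-\phi)\Theta$. So \eqref{bk} gives
\[
2\|\db u\|^2\geq\int_L(1-\phi)|u|^2\,\Theta\qquad\text{for all }u\in C_c^\infty(F).
\]
Lemma \ref{dual} applies near $p$ with $m=0$. It yields a meromorphic section of $E_+\otimes\cO(-np)$ with a simple pole at $p$. This is a holomorphic section of $E_+$ vanishing to order exactly $n-1$ at $p$. It is square integrable for $g_0$, because the metric on $\cO(np)$ is smooth across the punctures. As $n$ varies, these sections span an infinite-dimensional space of admissible sections. By \eqref{bound}, $\ind(L)=\infty$.
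\end{proof}

\subsection{Convergence of the flow}

\begin{proof}[Proof of Theorem \ref{flow}]
\textbf{Step 1. (Convergence under a curvature bound)}:
Let $F_t\colon L\to M$ be an MCF with $F_0\in\cI$ and with $|A|$ bounded on its maximal time interval. Then the flow exists for all time, and all derivatives of $A$ are bounded. The area is bounded, and $\int_0^\infty\|H\|^2dt<\infty$. By the compactness theorem for immersions \cite{Bre15}, some sequence $F_{t_j}$ converges smoothly, after reparametrization, to a minimal immersion of $L$. The Einstein metric $\bar g$ is real analytic, so Simon's theorem \cite{Sim83} shows that the whole flow converges to this immersion.

The limit has the same normal Euler number as $F_0$. By the definition of $\cI$ and Theorem \ref{main}, it is holomorphic or unstable. It remains to show that the initial data whose flow converges to an unstable minimal immersion form a meagre set.

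\textbf{Step 2. (A cone condition)}:
Let $\Sigma\colon L\to M$ be an unstable minimal immersion. For normal graphs $\exp_\Sigma u$, the MCF takes the form
\[
\partial_tu=-\cJ u+\mathcal R(u),
\]
where $\mathcal R$ is a smooth function of $(x,u,\na u,\na^2u)$ vanishing to second order at $u=0$. For small $\delta>0$, let $\cW_\Sigma$ be the set of smooth initial values whose solution exists for all time and satisfies $\|u\|_{C^3}\leq\delta$. Let $P$ be the $L^2$ projection onto the negative eigenspaces of $\cJ$. We claim that, if $\delta=\delta_\Sigma$ is small enough, then
\begin{equation}\label{cone}
\|P(u-u')\|\leq\|(1-P)(u-u')\|\qquad\text{for all }u,u'\in\cW_\Sigma .
\end{equation}

Let $w$ be the difference of the two solutions, and put $w_1=Pw$ and $w_2=w-w_1$. Then $\partial_tw=-\cJ w+\mathcal Ew$, where $\mathcal E$ is a linear operator of second order whose coefficients are $O(\delta)$ in $C^1$. Let $-\lambda<0$ be the largest negative eigenvalue of $\cJ$. We have $Q(w_2)\geq0$ and $\|w_2\|_{H^1}^2\leq C(Q(w_2)+\|w_2\|^2)$. Integrating by parts once in the error term, we get
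\[
\frac12\frac{d}{dt}\big(\|w_1\|^2-\|w_2\|^2\big)\geq\lambda\|w_1\|^2+Q(w_2)-C\delta\big(\|w_1\|^2+\|w_2\|^2+Q(w_2)\big).
\]
For small $\delta$, the right-hand side is at least $\frac\lambda2\|w_1\|^2$ whenever $\|w_1\|\geq\|w_2\|$. So if $\|w_1\|^2-\|w_2\|^2$ is positive at $t=0$, it grows exponentially. This is impossible because $w$ is bounded, and \eqref{cone} follows.

\textbf{Step 3. (Reduction to countably many sets)}:
Consider the map $(u,\varphi)\mapsto(\exp_\Sigma u)\circ\varphi$, where $\|u\|_{C^3}<\delta_\Sigma$ and $\varphi$ is a diffeomorphism of $L$. By the tubular neighbourhood theorem, it is a local diffeomorphism onto an open set of immersions. All of these spaces are second countable. So countably many $\Sigma$ suffice for these open sets to cover all unstable minimal immersions, and for each $\Sigma$ countably many local inverses account for all pairs $(u,\varphi)$. Write such a local inverse as $F\mapsto(u_V(F),\varphi_V(F))$, defined on an open set $V$.

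If the flow from $F_0$ converges to an unstable minimal immersion, then $F_0$ belongs to one of the countably many sets
\[
Z=\{F_0\in O:\ u_V(F_T)\in\cW_\Sigma\}.
\]
Here $T$ is a positive integer, and $O$ is the open set of initial data whose flow exists on $[0,T]$ and satisfies $F_T\in V$.

\textbf{Step 4. (Each set $Z$ is nowhere dense)}:
Suppose that $Z$ is dense in a nonempty open set $O'\subset O$. By continuity, \eqref{cone} holds for any two values of the smooth map $F_0\mapsto u_V(F_T)$ on $O'$. Hence the range of its differential lies in the cone $\{\|Pw\|\leq\|(1-P)w\|\}$. Since $P\neq0$, this range is not dense in $L^2$.

On the other hand, the normal part $v$ of a variation of the flow solves the linear parabolic system
\[
\na_tv=-\na^*\na v+W_tv ,
\]
with $W_t$ as in the proof of Proposition \ref{jac}, and $v(0)$ is arbitrary. The corresponding variation of $u_V(F_T)$ is the image of $v(T)$ under a fixed smooth bundle isomorphism. So some nonzero $L^2$ field $y_T$ is orthogonal to every $v(T)$. Solve the adjoint system backwards in time from $y_T$. The solution is orthogonal to every $v(0)$ at $t=0$, so it vanishes there. Backward uniqueness for parabolic systems \cite{LM60} then gives $y_T=0$, a contradiction. This completes the proof.
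\end{proof}

\end{document}
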